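\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Prism}{\boldsymbol{\Delta}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A converse to Fontaine's bound on the different}
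\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F30. Secondary: 11F80, 11S15}
\keywords{Different, good reduction, prismatic cohomology, Smith theory}

\begin{document}

\begin{abstract}
For a finite extension $L/K$ of $p$-adic fields, we prove that $\Ind_L^K\F_p$
is a subquotient of the mod $p$ \'etale cohomology, in some degree less than
$p^n$, of a variety with good reduction if and only if the different of $L/K$
divides $p^n$. Smooth hypersurfaces of dimension $p^n-1$ suffice, and the same
criterion holds over number fields. We deduce that for $p>2$ every mod $p$
torsion semistable representation with weights in $[0,r]$ occurs in a
hypersurface with good reduction of dimension less than $2p^3r$, whatever its
rank and whatever the ramification of $K$.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Fix a prime $p$ and a complete discretely valued extension $K$ of $\Q_p$ with
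perfect residue field $k$ and absolute ramification index $e$. Write
$G_K:=\Gal(\Kbar/K)$, let $C$ be the completion of $\Kbar$, and normalize its
valuation by $v(p)=1$. Integral $p$-adic Hodge theory attaches to a smooth and
proper formal $\OO_K$-scheme $\X$ a Breuil--Kisin module of height at most $i$
which governs the \'etale cohomology of $\X_C$ in degree $i$. Cais and Liu
\cite{CaisLiu} built this module from crystalline cohomology when $i<p-1$ and
there is no torsion, and a construction in general is now available
\cite{BMS2,BS}. This paper concerns the opposite direction: \emph{which Galois
modules come from the cohomology in degree $i$ of a variety with good
reduction?}

The basic obstruction is ramification. Fontaine \cite{Fontaine} bounded the
different of the field cut out by a finite flat group scheme, and conjectured
an analogue for $H^i$. Such bounds were proved for $e=1$ and $i<p-1$ by
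Fontaine and Abrashkin \cite{FontaineZ,Abrashkin}, for torsion semistable
representations by Hattori and Caruso--Liu \cite{Hattori,CarusoLiu}, and for
$H^i(\X_C,\F_p)$, with $p>2$ and arbitrary $e$ and $i$, by \v{C}oupek
\cite{Coupek}. The last two of these bounds grow like $\log_p i$. All of them
give only necessary conditions.

Less is known about sufficient conditions. In degree one there is Raynaud's
theorem that a finite flat commutative group scheme embeds in an abelian
scheme \cite[3.1.1]{BBM}. For finite $k$, Emerton and Gee \cite{EG} show that
every mod $p$ representation has a crystalline lift, and, if $p$ does not
divide twice its rank, that it is a local component of an automorphic one.
The weights that they obtain are bounded in terms of the rank, however, and
not in terms of the ramification.

We will show that for permutation modules the different is the only
obstruction, and find the exact threshold. Some notation is needed.
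Representations are continuous and finite-dimensional, and we say that one
\emph{occurs} in another if it is isomorphic to a subquotient of it.
Hodge--Tate weights are normalized so that those of $H^i$ lie in $[0,i]$. For
a finite extension $L/K$, not necessarily Galois, with different
$\mathfrak{D}_{L/K}$, put
\[
 d(L/K):=v(\mathfrak{D}_{L/K})\qquad\text{and}\qquad
 P_L:=\Ind_{G_L}^{G_K}\F_p=\F_p[\Hom_K(L,\Kbar)].
\]
By a \emph{good hypersurface} of dimension $i$ we mean a smooth hypersurface in
$\PP^{i+1}_{\OO_{K'}}$ with $K'/K$ finite and unramified, regarded as a smooth
projective $\OO_K$-scheme. When $k$ is infinite, one may take $K'=K$ in all of
our results.

\begin{theorem}\label{Main}
Let $L/K$ be a finite extension and $n\ge1$ an integer. The following are
equivalent.
\begin{enumerate}
\item The different of $L/K$ divides $p^n$.
\item $P_L$ occurs in $H^{p^n-1}(\X_C,\F_p)$ for a good hypersurface $\X$ of
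dimension $p^n-1$.
\item $P_L$ occurs in $H^i(\X_C,\F_p)$ for some $i<p^n$ and some smooth and
proper formal $\OO_K$-scheme $\X$.
\item $P_L$ occurs in $\Lambda/p\Lambda$ for a $G_K$-stable lattice $\Lambda$
in a crystalline representation with Hodge--Tate weights in $[0,p^n-1]$.
\end{enumerate}
\end{theorem}

There is no restriction on $p$, on $e$, or on $[L:K]$. The obstruction can be
stated in every degree.

\begin{theorem}\label{Bound}
Suppose that $P_L$ occurs in $H^i(\X_C,\F_p)$ for a smooth and proper formal
$\OO_K$-scheme $\X$, or in the reduction of a crystalline lattice with weights
in $[0,i]$. Then for every integer $m\ge0$,
\begin{equation}\label{ineq}
 d(L/K)\ \le\ m+\frac{i+1-p^m}{p^m(p-1)}.
\end{equation}
\end{theorem}

Every $\F_p$-representation $T$ of $G_K$ embeds in a sum of copies of
$P_{K(T)}$, where $K(T)$ is its splitting field. This leads to a converse of
the ramification bounds for arbitrary $T$. Let $G_K^{(\mu)}$ denote the
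ramification groups in the numbering of \cite{Fontaine}.

\begin{corollary}\label{Cor}
Let $T$ be an $\F_p$-representation of $G_K$, and let $n\ge1$.
\begin{enumerate}
\item If $d(K(T)/K)\le n$, then $T$ occurs in the middle mod $p$ cohomology of
a good hypersurface of dimension $p^n-1$. This applies whenever $G_K^{(\mu)}$
acts trivially on $T$ for all $\mu>en$.
\item One has $d(K(T)/K)\le n$ if and only if each tensor power of $T$ occurs
in $H^i(\X_C,\F_p)$ for some $i<p^n$ and some smooth and proper formal
$\OO_K$-scheme $\X$.
\item Let $p>2$ and $r\ge1$. If $T$ is a quotient of two lattices in a
semistable representation with weights in $[0,r]$, then $T$ occurs in the
middle mod $p$ cohomology of a good hypersurface of dimension less than
$2p^3r$.
\end{enumerate}
\end{corollary}

Thus for $p>2$ the mod $p$ representations of bounded crystalline weight, those
of bounded semistable weight, and those coming from good hypersurfaces of
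bounded dimension are the same, up to changing the bound by a factor that
depends only on $p$. The construction also works globally, with no parity or
automorphy hypothesis.

\begin{theorem}\label{Global}
Let $E/F$ be an extension of number fields and $n\ge1$. Then
$\Ind_{G_E}^{G_F}\F_p$ occurs in $H^i(X_{\overline F},\F_p)$, for some $i<p^n$
and some smooth projective $F$-scheme $X$ with good reduction at all places
above $p$, if and only if the $p$-part of $\mathfrak{D}_{E/F}$ divides $p^n$.
\end{theorem}

Let us indicate the limits of these statements. They concern subquotients and
$\F_p$-coefficients. We prove the converse of \eqref{ineq} only when $i+1$ is a
power of $p$, and we do not prove that a general torsion crystalline
representation with weights in $[0,i]$ occurs in degree exactly $i$; see
\S\ref{Further}.

The two directions of Theorem \ref{Main} are proved by unrelated methods. For
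necessity, we show that if $P_L$ has height at most $i$, then an element of
valuation $i/(p-1)$ in the tilt of $\OO_C$ vanishes in the mod $p$ prismatic
cohomology of $\OO_C/\mathfrak{D}_{L/K}\OO_C$. A Witt vector computation turns
this into \eqref{ineq}. For sufficiency, we enlarge $L$ until its different is
exactly $p^n$, so that $\OO_L$ is defined by a polynomial $f$ whose derivative
is divisible by $p^n$. Such an $f$ is the restriction to the diagonal of a
polynomial in $p^n$ variables that is invariant under a simply transitive
action of $(\Z/p)^n$. Along the diagonal, the partial derivatives of the
latter all equal $f'/p^n$, which is a unit in $\OO_L$. In this way the ramified
scheme $\operatorname{Spec}\OO_L$ becomes part of the fixed locus of a
$p$-group on a \emph{smooth} hypersurface. Smith theory on the generic fiber
then moves its $H^0$ into the middle cohomology of the hypersurface.

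Several of the ingredients have antecedents. The number $p^n-1$ appears in the
theorem of Antieau, Krause and Nikolaus \cite[Theorem 1.8]{AKN} that the class
$v_1$, of weight $p-1$, has nilpotence order $(p^n-1)/(p-1)$ in the mod $p$
syntomic cohomology of $\Z/p^n$. Lemma \ref{Nilp} is an analogue over $\OO_C$ of
the nonvanishing half of that result, and its proof follows the Witt vector
description of prismatic cohomology in \cite{BL}. Invariant hypersurfaces go
back to Godeaux and Serre \cite{SerreMexico}, who avoid the fixed locus where
we prescribe it. Lemma \ref{Smith} is Borel's form of Smith theory
\cite{Borel}; for Smith theory in \'etale cohomology see also \cite{Symonds}.

\section{Ring-theoretic preliminaries}\label{Rings}

In what follows $R$ denotes either $\OO_K$ or the semilocal ring
$\OO_F\otimes\Z_{(p)}$ of a number field $F$. In both cases $p$ lies in every
maximal ideal of $R$. Fix $n\ge1$ and put $N:=p^n$.

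\begin{definition}
A monic nonconstant polynomial $f\in R[y]$ is \emph{admissible} if $f'=Nh$ for
some $h\in R[y]$ whose image in $R[y]/(f)$ is a unit.
\end{definition}

An admissible $f$ has distinct roots in characteristic zero, and comparing
leading coefficients gives $N\mid\deg f$. Whether $h$ is a unit can be tested
modulo the maximal ideals of $R$. By the Leibniz rule, a product of admissible
polynomials that are pairwise coprime modulo each maximal ideal is again
admissible.

\begin{lemma}\label{Poly}
Let $L/K$ be finite with $d(L/K)\le n$.
\begin{enumerate}
\item There is a finite extension $L'/L$ with $d(L'/K)=n$.
\item For any such $L'$, the minimal polynomial $f$ of any generator of the
$\OO_K$-algebra $\OO_{L'}$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $d(L/K)<n$. Choose $a\in\OO_L$ with $v(a)=\min(1,n-d(L/K))$ and a
uniformizer $\pi_L$, and adjoin a root $z$ of the Eisenstein polynomial
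$z^p+az+\pi_L$. As $v(pz^{p-1})>1\ge v(a)$, we have
$d(L(z)/L)=v(pz^{p-1}+a)=v(a)$. Since $d$ is additive in towers, at most $n$
such steps prove (1).

Generators $y_0$ of $\OO_{L'}$ exist as $k$ is perfect, and $f'(y_0)$ generates
the different \cite[III, \S6]{Serre}. So $f'(y_0)$ is $N$ times a unit. The
powers $y_0^j$ with $j<\deg f$ form an $\OO_K$-basis of $\OO_{L'}$, so every
coefficient of $f'$ is divisible by $N$. This gives (2).
\end{proof}

Next let $\OO^\flat$ be the tilt of $\OO_C$, with fraction field $C^\flat$ and
valuation $v(a):=v(a^\sharp)$. Choose $\varpi\in\OO^\flat$ with
$\varpi^\sharp=p$, and put
\[
 A:=W(\OO^\flat),\qquad \xi:=[\varpi]-p,
\]
so that $(A,(\xi))$ is the perfect prism with $A/\xi=\OO_C$. We recall three
facts from \cite[\S7]{BS} about a quasiregular semiperfectoid $\OO_C$-algebra
$S$.
\begin{itemize}
\item There is an initial prism $(\Prism_S,I)$ equipped with a map
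$S\to\Prism_S/I$. It is functorial in the ring $S$, and $\Prism_{\OO_C}=A$.
\item By the Hodge--Tate comparison, $\Prism_S/I$ is $p$-completely flat over
$S$. Hence $p,\xi$ is a regular sequence in $\Prism_S$ if $S$ is $p$-torsion
free.
\item If $S=\OO_C/(\gamma^\sharp)$ for a nonzero nonunit $\gamma\in\OO^\flat$,
then $\Prism_S$ is the derived $(p,\xi)$-completion of the $\delta$-$A$-algebra
obtained by freely adjoining a solution $z$ of $\xi z=[\gamma]$.
\end{itemize}

\begin{lemma}\label{Nilp}
Let $c\in\OO_C$ have valuation $d$ with $0<d<\infty$. If $a\in\OO^\flat=A/p$
maps to zero in $\Prism_{\OO_C/(c)}/p$, then for every $m\ge0$
\[
 v(a)\ \ge\ p^m(d-m)+\frac{p^m-1}{p-1}.
\]
\end{lemma}

\begin{proof}
Choose $\gamma\in\OO^\flat$ with $\gamma^\sharp=c$. Let $Q$ be the
$\OO^\flat$-subalgebra of the polynomial ring $C^\flat[Y]$ generated by
\[
 z_j:=Y^{p^j}/\varpi^{(j+1)p^j}\qquad(j\ge0).
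\]
These satisfy $\varpi z_0=Y$ and $\varpi^{p^{j+1}}z_{j+1}=z_j^p$. Put
$Q':=Q/(Y-\gamma)$. The Witt vector $z:=(z_0,z_1,\dots)\in W(Q')$ then satisfies
\[
 [\varpi]z=(\varpi z_0,\varpi^pz_1,\varpi^{p^2}z_2,\dots)
 =(\gamma,z_0^p,z_1^p,\dots)=[\gamma]+pz,
\]
that is, $\xi z=[\gamma]$. Compose the resulting map of $\delta$-$A$-algebras
with $W(Q')\to Q'/\varpi^r$. As $p$ and $\xi$ are nilpotent in the target, we
obtain an $\OO^\flat$-algebra map $\Prism_{\OO_C/(c)}/p\to Q'/\varpi^r$ for each
$r\ge1$. Hence for each $r$ we may write
\begin{equation}\label{relation}
 a=(Y-\gamma)q+\varpi^rq'\qquad\text{with }q,q'\in Q.
\end{equation}

For $q=\sum_lq_lY^l\in C^\flat[Y]$ put $\lambda(q):=\sum_{l<p^m}q_l\gamma^l$. Then
$\lambda(a)=a$, and a telescoping sum gives
$\lambda((Y-\gamma)q)=-\gamma^{p^m}q_{p^m-1}$. Only finitely many monomials in
the $z_j$ have degree less than $p^m$ in $Y$, so $v\circ\lambda$ is bounded
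below on $Q$. Replacing $z_j^p$ by $z_{j+1}$ in a monomial preserves its degree
and increases the power of $\varpi$ in its denominator. Among the monomials of
degree $p^m-1$, the one with the largest denominator is therefore
$(z_0\cdots z_{m-1})^{p-1}$. So for $q\in Q$,
\[
 v(q_{p^m-1})\ \ge\ -\sum_{j<m}(p-1)(j+1)p^j\ =\ -mp^m+\frac{p^m-1}{p-1}.
\]
Now apply $\lambda$ to \eqref{relation} and let $r\to\infty$.
\end{proof}

\section{Frobenius modules and the different}\label{Frob}

In this section we prove Theorem \ref{Bound}. We isolate the part of the
structure of a mod $p$ prismatic $F$-crystal that the argument uses.

A \emph{test triple} $(B,\alpha,\beta)$ consists of a prism $(B,I)$ and two maps
of prisms $\alpha,\beta:A\to B$ that induce the same map $\OO_K\to B/I$, such
that $p,\alpha(\xi)$ is a regular sequence in $B$. Both $\alpha(\xi)$ and
$\beta(\xi)$ generate $I$. Hence $\Bbar:=B/p$ is $\varpi$-adically complete and
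torsion free, so flat, over $\OO^\flat$ through either map. A map of test
triples is a map of prisms compatible with $\alpha$ and with $\beta$. For an
$\OO^\flat$-module $M$ we write $\alpha^*M:=M\otimes_{\OO^\flat,\alpha}\Bbar$.

\begin{definition}\label{Def:descent}
A \emph{descent module of height at most $i$} is a finite free
$\OO^\flat$-module $M$ equipped with
\begin{itemize}
\item a Frobenius-semilinear map $\varphi:M\to M$ whose linearization has
cokernel killed by $\varpi^i$, and
\item for each test triple, a $\varphi$-equivariant $\Bbar$-linear isomorphism
$\varepsilon_{\alpha,\beta}:\alpha^*M\to\beta^*M$, compatible with maps of test
triples and satisfying
$\varepsilon_{\beta,\beta'}\circ\varepsilon_{\alpha,\beta}
=\varepsilon_{\alpha,\beta'}$.
\end{itemize}
We put $T(M):=M[1/\varpi]^{\varphi=1}$, and let $g\in G_K$ act on it through the
isomorphism $\varepsilon_{g,\id}$ attached to the triple $(A,g,\id)$. An
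$\F_p$-representation of $G_K$ has \emph{height at most $i$} if it is
isomorphic to such a $T(M)$.
\end{definition}

As $C^\flat$ is algebraically closed, $M[1/\varpi]=T(M)\otimes_{\F_p}C^\flat$.

\begin{proposition}\label{Examples}
The following representations have height at most $i$:
\begin{enumerate}
\item $H^i(\X_C,\F_p)$, for $\X$ a smooth and proper formal $\OO_K$-scheme;
\item $\Lambda/p\Lambda$, for $\Lambda$ a crystalline lattice with weights in
$[0,i]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $H$ be the $i$-th cohomology of
$R\Gamma_{\Prism}(\X_{\OO_C}/A)\otimes^{\mathbb L}_AA/p$. By
\cite[Theorem 1.8]{BS}, prismatic cohomology is a perfect complex, it commutes
with base change, and there is a functorial isomorphism
$H[1/\varpi]^{\varphi=1}\simeq H^i(\X_C,\F_p)$. In particular $M:=H/\mathrm{tors}$
is finite free. For a test triple, base change and the flatness of $\Bbar$
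identify both $\alpha^*H$ and $\beta^*H$ with the $i$-th cohomology of
$R\Gamma_{\Prism}(\X_{B/I}/B)\otimes^{\mathbb L}_B\Bbar$. Dividing by $I$-power
torsion gives $\varepsilon_{\alpha,\beta}$.

The bound on the height is due to Li and Liu \cite[\S7]{LiLiu}, and may be seen
as follows. Let $\Prism$ be the prismatic complex on the \'etale site of
$\X_{\OO_C}$. Frobenius induces $\varphi^*\Prism\simeq L\eta_\xi\Prism$
\cite[Theorem 15.3]{BS}. The cohomology sheaves of $\Prism/\xi$ are $p$-torsion
free, so this gives $\varphi^*(\Prism/p)\simeq L\eta_\varpi(\Prism/p)$
\cite[Lemma 5.16]{Bhatt}. Finally, multiplication by $\varpi^i$ on
$\tau^{\le i}(\Prism/p)$ factors through $\tau^{\le i}L\eta_\varpi(\Prism/p)$
\cite[Lemma 6.9]{BMS1}.

For (2), by \cite[Theorem 5.6]{BSF} the lattice $\Lambda$ is the \'etale
realization of a prismatic $F$-crystal $\mathcal E$ in vector bundles on
$\OO_K$. Its value on a Breuil--Kisin prism is the module of \cite{Kisin}, which
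has height at most $i$; see \cite[\S7]{BSF}. Take $M:=\mathcal E(A)/p$, with
$\varepsilon$ given by the crystal property.
\end{proof}

Let $M$ be a descent module and $T=T(M)$. After inverting $I$, both $\alpha^*M$
and $\beta^*M$ become $T\otimes\Bbar[1/I]$. In a basis of $T$, the map
$\varepsilon_{\alpha,\beta}$ is thus a matrix over $\Bbar[1/I]$. It commutes with
$\varphi$, so its entries satisfy $x^p=x$. We compute them at \emph{points} of
$B$, by which we mean maps of prisms $s:B\to W(\OO_{C'}^\flat)$ to the perfect
prism of a complete algebraically closed extension $C'$ of $K$.

\begin{lemma}\label{Points}
Let $(B,\alpha,\beta)$ be a test triple.
\begin{enumerate}
\item If $x\in\Bbar[1/I]$ satisfies $x^p=x$ and $s(x)=0$ for all points $s$, then
$x=0$.
\item For each point $s$ there is $g_s\in G_K$ with $s\alpha=s\beta\circ g_s$,
and $s(\varepsilon_{\alpha,\beta})$ is the matrix of $g_s$ acting on $T$.
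\end{enumerate}
\end{lemma}

\begin{proof}
If $x\ne0$, then $x^{p-1}$ is a nonzero idempotent of $\Bbar[1/I]$, which is a
Banach $C^\flat$-algebra through $\alpha$. A nonzero Banach algebra has nonempty
spectrum \cite[Theorem 1.2.1]{Berkovich}. So there is a bounded homomorphism
from $\Bbar[1/I]$ to a complete algebraically closed extension $\Omega$ of
$C^\flat$ that does not kill $x$. It carries the power-bounded subring $\Bbar$
into $\OO_\Omega$, and $B\to\OO_\Omega$ lifts uniquely to a map of
$\delta$-rings $B\to W(\OO_\Omega)$. This is a point, with $C'$ the untilt of
$\Omega$ over $C$, and (1) follows.

The maps $s\alpha$ and $s\beta$ induce two continuous $K$-embeddings $C\to C'$,
which differ by an element $g_s$ of $G_K$. A map of perfect prisms is
determined by the induced map of perfectoid rings \cite[Theorem 3.10]{BS}, so
$s\alpha=s\beta\circ g_s$. Then $s(\varepsilon_{\alpha,\beta})$ is the base
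change of $\varepsilon_{g_s,\id}$ along $s\beta$, which proves (2).
\end{proof}

\begin{lemma}\label{Subquot}
Finite direct sums and subquotients of representations of height at most $i$
have height at most $i$.
\end{lemma}

\begin{proof}
The case of sums is clear. Let $T'\subseteq T=T(M)$ be $G_K$-stable, and put
$M':=M\cap(T'\otimes C^\flat)$ and $M'':=M/M'$. The module $M''$ is finitely
generated and torsion free over a valuation ring, so $M''$ and $M'$ are finite
free. The linearization of $\varphi$ is injective on $M''$, so the cokernels of
the three linearizations form a short exact sequence, and all are killed by
$\varpi^i$. By Lemma \ref{Points}, the matrices
$\varepsilon_{\alpha,\beta}^{\pm1}$ preserve $T'\otimes\Bbar[1/I]$. As
$\alpha^*M''$ has no $I$-torsion, $\alpha^*M'$ is the intersection of this
submodule with $\alpha^*M$, and likewise for $\beta$. Hence
$\varepsilon_{\alpha,\beta}$ induces the required isomorphisms for $M'$ and
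$M''$, and $T(M')=T'$, $T(M'')=T/T'$.
\end{proof}

Choose $t\in\OO^\flat$ with $t^{p-1}=\varpi$. The next estimate is standard.

\begin{lemma}\label{Sandwich}
If $M$ has height at most $i$ and $T=T(M)$, then
\[
 t^i(T\otimes\OO^\flat)\subseteq M\subseteq T\otimes\OO^\flat.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the matrix expressing a basis of $M$ in a basis of $T$. Then
$\varphi(Y)=YU$, where $U$ and $\varpi^iU^{-1}$ have entries in $\OO^\flat$. Write
$v(Y)$ for the least valuation of an entry. We get $pv(Y)\ge v(Y)$, so
$v(Y)\ge0$. From $\varphi(Y^{-1})=U^{-1}Y^{-1}$ we get
$pv(Y^{-1})\ge v(Y^{-1})-i$, so $v(Y^{-1})\ge-i/(p-1)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Bound}$]
By Proposition \ref{Examples} and Lemma \ref{Subquot}, we have $P_L=T(M)$ with
$M$ of height at most $i$. Embed $L$ in $\Kbar$ and write $\OO_L=\OO_K[y_0]$. Let
$f$ be the minimal polynomial of $y_0$, and factor $f=(y-y_0)f_1$ in $\OO_C[y]$.
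Then $c:=f_1(y_0)=f'(y_0)$ has valuation $d:=d(L/K)$. The right side of
\eqref{ineq} is nonnegative, so we may assume that $d>0$.

The representation $P_L$ has a basis indexed by the roots of $f$, which $G_K$
permutes. For a test triple, let $\chi_{\alpha,\beta}\in\Bbar[1/I]$ be the
diagonal entry of $\varepsilon_{\alpha,\beta}$ at the basis vector $\tau$ indexed
by $y_0$. By Lemma \ref{Sandwich}, $t^i\tau\in M$, and
$\varepsilon_{\alpha,\beta}$ carries $\alpha^*M$ into
$\beta^*M\subseteq P_L\otimes\Bbar$. Therefore
\[
 b_{\alpha,\beta}:=\alpha(t^i)\,\chi_{\alpha,\beta}\quad\text{lies in }\Bbar,
\]
and its formation is compatible with maps of test triples.

Now consider the $p$-adically completed tensor products
\[
 S:=\OO_C\widehat\otimes_{\OO_K}\OO_C
   =(\OO_C[y]/(f))\widehat\otimes_{\OO_L}\OO_C,\qquad
 S_1:=(\OO_C[y]/(f_1))\widehat\otimes_{\OO_L}\OO_C,
\]
where $\OO_L$ maps to the left factors by $y_0\mapsto y$. The map
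$\OO_L\to\OO_C$ is quasisyntomic, and $\OO_C[y]/(f)$ and $\OO_C[y]/(f_1)$ are
finite flat complete intersections over $\OO_C$. Moreover Frobenius is
surjective on $S/p$ and on its quotient $S_1/p$. So $S$ and $S_1$ are $p$-torsion
free and quasiregular semiperfectoid. The multiplication map $S\to\OO_C$ sends
$y$ to $y_0$ and $f_1(y)$ to $c$. We thus have commutative squares
\[
 \begin{array}{ccc}
 S&\longrightarrow&\OO_C\\
 \downarrow&&\downarrow\\
 S_1&\longrightarrow&\OO_C/(c)
 \end{array}
 \qquad\text{and}\qquad
 \begin{array}{ccc}
 \Prism_S&\longrightarrow&A\\
 \downarrow&&\downarrow\\
 \Prism_{S_1}&\longrightarrow&\Prism_{\OO_C/(c)}.
 \end{array}
\]
The two maps $\OO_C\to S$ make $\Prism_S$, and by composition $A$ and
$\Prism_{S_1}$, into test triples. Let $b\in\Prism_S/p$ be the element defined
above.

On $A$ we have $\alpha=\beta=\id$, so $b$ maps to $t^i$ in $A/p$. At a point $s$ of
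$\Prism_{S_1}$, the element $s\beta(y_0)\in C'$ is a root of $s\alpha(f_1)$. As
$f$ is separable, it differs from $s\alpha(y_0)$. So $g_s$ moves $y_0$, and
$s(\chi_{\alpha,\beta})=0$ by Lemma \ref{Points}(2). By Lemma \ref{Points}(1),
$b$ maps to zero in $\Prism_{S_1}/p$. The second square now shows that $t^i$
maps to zero in $\Prism_{\OO_C/(c)}/p$. Lemma \ref{Nilp} gives
\[
 \frac{i}{p-1}\ \ge\ p^m(d-m)+\frac{p^m-1}{p-1},
\]
which is \eqref{ineq}.
\end{proof}

\section{Invariant hypersurfaces}\label{Hyp}

We return to the ring $R$ of \S\ref{Rings}. Let $\Gamma:=(\Z/p)^n$ act on
$\PP^N_R$, with coordinates $w$ and $(y_a)_{a\in\Gamma}$, by fixing $w$ and
translating the indices $a$. Let $\ell\subset\PP^N_R$ be the line on which all
the $y_a$ are equal; it has coordinates $(y:w)$. The following example shows
the mechanism.

\begin{example}
Let $n=1$ and $u\in R^\times$, so that $y^p-u$ is admissible. The affine
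hypersurface $\prod_ay_a=u$ is smooth over $R$, while its scheme of
$\Gamma$-fixed points is the ramified scheme $y^p=u$. This is possible only
because $p$ divides the order of $\Gamma$.
\end{example}

We will \emph{enlarge} $R$ as follows. If its residue field is infinite, we do
nothing. Otherwise we replace $R$ by $R[z]/(q)$, where $q$ is a monic polynomial
of large degree that is irreducible modulo each maximal ideal. This is a finite
\'etale $R$-algebra of the same kind as $R$, with residue fields as large as
we wish.

\begin{proposition}\label{Bertini}
Let $f\in R[y]$ be admissible of degree $D\ge pN$. After enlarging $R$, there
is a $\Gamma$-invariant form $\Phi$ of degree $D+1$ such that
\begin{equation}\label{restrict}
 \Phi|_\ell=w^{D+1}f(y/w)
\end{equation}
and the hypersurface $\X=\{\Phi=0\}\subset\PP^N_R$ is smooth over $R$.
\end{proposition}

We treat the points on $\ell$ and the points off $\ell$ in two lemmas.

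\begin{lemma}\label{OnLine}
There is an invariant form $\Phi_0$ of degree $D+1$ satisfying
\eqref{restrict}. For any such form, the closed fibers of $\{\Phi_0=0\}$ are
smooth at their points on $\ell$.
\end{lemma}

\begin{proof}
Write $f=\sum_jc_jy^j$ and $f'=Nh$. Choose a subgroup $H_j\subseteq\Gamma$ of
order $\gcd(j,N)$. As $N$ divides $jc_j$ and integers prime to $p$ are units in
$R$, the index $[\Gamma:H_j]$ divides $c_j$. We may therefore take
\[
 \Phi_0:=\sum_{j=0}^{D}\frac{c_j}{[\Gamma:H_j]}\,w^{D+1-j}
 \sum_{J\in\Gamma/H_j}\ \prod_{a\in J}y_a^{\,j/|H_j|}.
\]
For any invariant $\Phi_0$ satisfying \eqref{restrict}, the $N$ derivatives
$\partial\Phi_0/\partial y_a$ have the same restriction to $\ell$, and by the
chain rule the sum of these restrictions is $Nw^Dh(y/w)$. As $R$ is torsion
free,
\[
 (\partial\Phi_0/\partial y_a)|_\ell=w^Dh(y/w).
\]
Since $f$ and $h$ have no common zero in a closed fiber, this settles the
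points with $w\ne0$. At $(y:w)=(1:0)$ we have $\partial\Phi_0/\partial w=1$,
because $f$ is monic.
\end{proof}

Let $V$ be the $R$-module of invariant forms of degree $D+1$ that vanish on
$\ell$. It is finite free, and as it is a kernel, its formation commutes with
flat base change. Let $\Omega$ be an algebraic closure of a residue field of
$R$.

\begin{lemma}\label{OffLine}
Let $x\in\Omega^{N+1}$ have stabilizer $H\ne\Gamma$. Then the linear map
$\Psi\mapsto d\Psi(x)$ on $V\otimes_R\Omega$ has rank at least $[\Gamma:H]+1$.
\end{lemma}

\begin{proof}
Since $\Omega$ has no nontrivial $p$-th roots of unity, the other
$[\Gamma:H]-1$ points in the orbit of $x$ are not proportional to $x$. For each
of them choose a linear form that vanishes there and not at $x$. Choose also
$a,b\in\Gamma$ such that $y_a-y_b$ does not vanish at $x$. Now $p|H|$ divides
$N$, hence $D$, and $D/(p|H|)\ge[\Gamma:H]$. So we may multiply our linear
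forms by a positive power of $y_a-y_b$ to obtain a form $q$ of degree
$D/(p|H|)$. Put
\[
 \rho:=\prod_{\sigma\in H}\sigma(q)^p.
\]
This $H$-invariant form of degree $D$ has $d\rho=0$. It is nonzero at $x$ and
vanishes at the other points of the orbit.

Let $\lambda$ be either $w$ or the sum of the variables indexed by a coset of
$H$. These are $[\Gamma:H]+1$ independent $H$-invariant linear forms. Set
\[
 \Psi_\lambda:=\sum_{\sigma\in\Gamma/H}\sigma(\lambda\rho).
\]
If the coefficients of the chosen linear factors of $q$ are replaced by
indeterminates, with $y_a-y_b$ left unchanged, this formula defines an
invariant form vanishing on $\ell$ over a polynomial ring over $R$. So
$\Psi_\lambda$ lies in the image of $V\otimes_R\Omega$. Finally
$d\Psi_\lambda(x)=\rho(x)\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{Bertini}$]
We look for $\Phi=\Phi_0+\Psi$ with $\Psi\in V$. A point of $\PP^N(\Omega)$ off
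$\ell$ is represented by a vector $x$ with stabilizer $H\ne\Gamma$. For given
$H$, such points lie in a linear subspace of $\PP^N$ of dimension
$[\Gamma:H]$. By Lemma \ref{OffLine}, the $\Psi\in V\otimes\Omega$ with
$d(\Phi_0+\Psi)(x)=0$ form either the empty set or an affine subspace of
codimension at least $[\Gamma:H]+1$. So the union of these sets over all $H$
and $x$ is not dense in $V\otimes\Omega$.

Together with Lemma \ref{OnLine}, this shows that for each residue field
$\kappa$ of $R$, the open subset of the affine space $V\otimes\kappa$ on which
$\Phi_0+\Psi$ defines a smooth hypersurface is nonempty. After enlarging $R$,
each of these finitely many open sets has a rational point. Lift these points
to a single $\Psi\in V$ by the Chinese remainder theorem. Then $\X$ is flat and
proper over $R$ with smooth closed fibers, so it is smooth.
\end{proof}

\section{\'Etale cohomology}\label{Etale}

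Let $F$ denote the fraction field of $R$, so that $F=K$ in the local case. In
this section $H^j(Y)$ stands for the $G_F$-module $H^j(Y_{\overline F},\F_p)$,
and similarly for the cohomology of pairs.

\begin{lemma}\label{Smith}
Let $\Sigma=\Z/p$ act on a quasi-projective $F$-scheme $U$, fixing a point
$x\in U(F)$. Assume that $H^j(U,x)=0$ for all $j\ne m$. Then $H^j(U^\Sigma,x)$
occurs in $H^m(U,x)$ for every $j$.
\end{lemma}

\begin{proof}
We use the $\Sigma$-equivariant \'etale cohomology $H^*_\Sigma$ of the geometric
fibers. The action of $\Sigma$ is defined over $F$, so all the maps below
commute with $G_F$.

Let $\pi:U\to U/\Sigma$ be the quotient, and let $\mathcal F$ be the extension
by zero of the constant sheaf $\F_p$ on $U\setminus U^\Sigma$. The stalks of
$\pi_*\mathcal F$ are free $\F_p[\Sigma]$-modules, so
$H^r_\Sigma(U,U^\Sigma)$ is the cohomology of the sheaf
$(\pi_*\mathcal F)^\Sigma$ on $(U/\Sigma)_{\overline F}$. It vanishes for
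$r>2\dim U$. For large $r$ we therefore have
\[
 H^{r-m}(\Sigma,H^m(U,x))\simeq H^r_\Sigma(U,x)\simeq H^r_\Sigma(U^\Sigma,x)
 \simeq\bigoplus_jH^{r-j}(\Sigma,\F_p)\otimes H^j(U^\Sigma,x),
\]
by the Hochschild--Serre spectral sequence on the left and the K\"unneth
formula on the right. By the periodic resolution for a cyclic group, the left
side is a subquotient of $H^m(U,x)$. Each $H^{r-j}(\Sigma,\F_p)$ with $j\le r$ is
one-dimensional with trivial Galois action, and the lemma follows.
\end{proof}

\begin{lemma}\label{Complement}
Let $m\ge1$, let $Y\subset\PP^m_F$ be a smooth hypersurface of degree prime to
$p$, and let $x$ be a rational point of $U:=\PP^m\setminus Y$. Then $H^j(U,x)=0$
for $j\ne m$, and $H^m(U,x)=H^m(U)$ embeds in $H^{m-1}(Y)(-1)$.
\end{lemma}

\begin{proof}
If $\eta$ is the hyperplane class, the Gysin map sends $\eta^j|_Y$ to
$(\deg Y)\eta^{j+1}$. It is thus onto the cohomology of $\PP^m$ in positive
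degrees, and for $j\ge1$ the Gysin sequence gives
\[
 H^j(U)=\ker\bigl(H^{j-1}(Y)(-1)\to H^{j+1}(\PP^m)\bigr).
\]
This vanishes for $1\le j<m$ by the weak Lefschetz theorem. As $U$ is affine
and geometrically connected, $H^j(U,x)$ also vanishes for $j>m$ and $j=0$.
\end{proof}

\begin{theorem}\label{Realize}
Let $f\in R[y]$ be admissible, with set of roots $Z\subset\overline F$, and let
$r\ge1$. There are an enlargement $R'$ of $R$ and a smooth hypersurface
$\X\subset\PP^N_{R'}$ such that $\F_p[Z]^{\oplus r}$ occurs in the $G_F$-module
$H^{N-1}(\X\times_R\overline F,\F_p)$.
\end{theorem}

\begin{proof}
Here we allow finitely many successive enlargements. Let $F'$ be the fraction
field of $R'$. The cohomology of $\X\times_R\overline F$ is induced from that of
$\X\times_{R'}\overline F$. Induction is exact, and any $G_F$-module embeds in
the induction of its restriction to $G_{F'}$. So we are free to replace $R$ by
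an enlargement.

We may assume that $r\ge p$. After enlarging $R$, choose $u_1,\dots,u_r\in R$
such that the polynomials $f(y+u_j)$ are pairwise coprime modulo each maximal
ideal. Their product is admissible of degree at least $pN$, and its roots form
$r$ copies of the $G_F$-set $Z$. It is therefore enough to show that $\F_p[Z]$
occurs in $H^{N-1}(X)$ when $\deg f=D\ge pN$ and $X$ is the generic fiber of the
hypersurface of Proposition \ref{Bertini}. Its degree $D+1$ is prime to $p$.

Choose subgroups $0=\Gamma_0\subset\dots\subset\Gamma_n=\Gamma$ with
$|\Gamma_j|=p^j$. Let $\Pi_j\subseteq\PP^N_F$ be the projective space of the
$\Gamma_j$-invariant vectors. It has dimension $N_j:=p^{n-j}$, and
$\Pi_n=\ell_F$. Put $U_j:=\Pi_j\setminus X$, and fix $x\in U_n(F)$.

The group $\Sigma_j:=\Gamma_{j+1}/\Gamma_j$ acts on $\Pi_j$. As $F$ has
characteristic zero, $\Pi_{j+1}$ is open and closed in $\Pi_j^{\Sigma_j}$, and
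the fixed scheme of a finite group on a smooth $F$-scheme is smooth. By
induction, $X\cap\Pi_j$ is smooth for all $j$. It is a hypersurface of degree
$D+1$ in $\Pi_j$, because $\Phi|_\ell\ne0$. By Lemma \ref{Complement},
$H^*(U_j,x)$ is concentrated in degree $N_j$. Since $U_{j+1}$ is open and closed
in $U_j^{\Sigma_j}$, Lemma \ref{Smith} shows that
\[
 H^{N_{j+1}}(U_{j+1})\quad\text{occurs in}\quad H^{N_j}(U_j)\qquad(0\le j<n).
\]
At one end of this chain, $H^N(U_0)$ embeds in $H^{N-1}(X)(-1)$. At the other,
\eqref{restrict} gives $U_n=\mathbf A^1\setminus\{f=0\}$, so
$H^1(U_n)\simeq\F_p[Z](-1)$. Twisting by $\F_p(1)$ completes the proof.
\end{proof}

\begin{remark}
If a scheme with geometrically connected fibers is wanted, one can replace
$\X$ by its Weil restriction from $R'$ to $R$. This is smooth and projective
over $R$, and by the K\"unneth formula its $H^{N-1}$ contains
$H^{N-1}(\X\times_R\overline F,\F_p)$.
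\end{remark}

\begin{proof}[Proof of Theorem $\ref{Main}$]
Assume (1), and take $L'$ and $f$ as in Lemma \ref{Poly}. The roots of $f$ form
the $G_K$-set $Z=\Hom_K(L',\Kbar)$, which surjects onto $\Hom_K(L,\Kbar)$. So
$P_L$ is a quotient of $\F_p[Z]$, and Theorem \ref{Realize} gives (2), even for
$P_L^{\oplus r}$ with $r$ arbitrary.

Clearly (2) implies (3). It also implies (4): the $\Z_p$-cohomology of a smooth
hypersurface is torsion free, and $H^{N-1}(\X_C,\Q_p)$ is crystalline with
weights in $[0,N-1]$. Finally, each of (3) and (4) implies (1), by Theorem
\ref{Bound} with $m=n$ and $i\le p^n-1$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{Cor}$]
Put $L:=K(T)$. As $T$ embeds in $P_L^{\oplus\dim T}$, the first assertion of (1)
was proved above. The second follows because $e\cdot d(L/K)$ is at most the
largest break of $L/K$ in Fontaine's numbering
\cite[Proposition 1.3]{Fontaine}.

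The tensor powers of $T$ are split by $L$, so (1) gives one half of (2). For
the other, every $\F_p$-valued function on $\Gal(L/K)$ is a polynomial in the
matrix coefficients of $T$. Hence $P_L$ is a quotient of a finite sum of tensor
powers of $T$. By Proposition \ref{Examples} and Lemma \ref{Subquot} it has
height at most $p^n-1$. This is all that the proof of Theorem \ref{Bound} uses,
so $d(L/K)\le n$.

For (3), write $r/(p-1)=p^ab$ with $a\ge0$ an integer and $1/p<b\le1$. The bound
of Caruso and Liu \cite[\S1]{CarusoLiu} for representations killed by $p$ is
\[
 e\cdot d(L/K)<1+e(1+a+b)-p^{-1-a}.
\]
It does not depend on the sign convention for weights, as $T$ and its dual
have the same splitting field. Thus (1) applies with $n=a+3$, and
$p^{a+3}<p^4r/(p-1)\le2p^3r$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Global}$]
Let $\mathfrak q$ run over the primes of $E$ above $p$, and let $\mathfrak p$
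denote the prime of $F$ below $\mathfrak q$. The restriction of
$\Ind_{G_E}^{G_F}\F_p$ to $G_{F_\mathfrak p}$ has $P_{E_\mathfrak q}$ as a direct
summand, so necessity follows from Theorem \ref{Main}.

Conversely, Lemma \ref{Poly} gives extensions $L_\mathfrak q/E_\mathfrak q$ with
$d(L_\mathfrak q/F_\mathfrak p)=n$. Passing to unramified extensions, we may
assume that $s:=[L_\mathfrak q:E_\mathfrak q]$ is independent of $\mathfrak q$
and as large as we wish. Any generator of the residue field extension lifts to
a generator $y_\mathfrak q$ of $\OO_{L_\mathfrak q}$ over $\OO_{F_\mathfrak p}$
\cite[III, \S6]{Serre}. For large $s$ we can thus arrange that the minimal
polynomials $f_\mathfrak q$ of the $y_\mathfrak q$ over $F_\mathfrak p$, for the
primes $\mathfrak q$ above a given $\mathfrak p$, are pairwise coprime modulo
$\mathfrak p$. Then $\prod_{\mathfrak q\mid\mathfrak p}f_\mathfrak q$ is admissible
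over $\OO_{F_\mathfrak p}$.

The minimal polynomial $g_\mathfrak q$ of $y_\mathfrak q$ over $E_\mathfrak q$ has
degree $s$ and norm $f_\mathfrak q$. Choose a monic $g\in\OO_E[y]$ of degree $s$
with $g\equiv g_\mathfrak q\bmod p^{n+1}$ for all $\mathfrak q$, and let
$f\in\OO_F[y]$ be its norm. Then
$f\equiv\prod_{\mathfrak q\mid\mathfrak p}f_\mathfrak q\bmod p^{n+1}$ for each
$\mathfrak p$, so $f$ is admissible over $R=\OO_F\otimes\Z_{(p)}$. In particular
$f$ is separable, and each of its roots is a root of $\sigma(g)$ for exactly one
$\sigma\in\Hom_F(E,\overline F)$. This defines a $G_F$-equivariant surjection
from the set of roots of $f$ to $\Hom_F(E,\overline F)$. The generic fiber of the
$R$-scheme $\X$ of Theorem \ref{Realize} is then the required $X$.
\end{proof}

\section{Further directions}\label{Further}

We close with two questions that our methods leave open.

\subsection{Intermediate degrees}
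For ramified $L/K$, let $i(L)$ be the least $i$ such that $P_L$ occurs in $H^i$
of a smooth and proper formal $\OO_K$-scheme. Put $d=d(L/K)$ and
$n=\lceil d\rceil$. Theorem \ref{Main}, and Theorem \ref{Bound} with $m=n-1$,
give
\[
 (p^n-1)-(n-d)p^{n-1}(p-1)\ \le\ i(L)\ \le\ p^n-1.
\]
In particular $i(L)=p^d-1$ when $d$ is an integer. Is $i(L)$ always the lower
bound, rounded up? For crystalline weights, equality in \eqref{ineq} does occur
in other degrees: if $L/K=\Q_p(\mu_p)/\Q_p$, then $d=(p-2)/(p-1)$ and $P_L$ is
the reduction of $\bigoplus_{j=0}^{p-2}\Z_p(-j)$. Our construction is tied to the
degrees $p^n-1$ by its use of the regular representation of a $p$-group.

\subsection{General modules and other coefficients}
One may ask whether the factor $2p^3$ in Corollary \ref{Cor} can be removed for
torsion crystalline representations, and whether any bound independent of $m$
holds for the quotients $\Lambda/p^m\Lambda$ of a fixed crystalline lattice. The
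second question needs a further idea, since the cohomology of $\Z/p$ used in
Lemma \ref{Smith} is killed by $p$.

\end{document}
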